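# A random Gibbs bundle method for nonsmooth finite-sum optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider minimizing the average of $m$ convex Lipschitz functions of $n$ variables, each accessible only through its values and subgradients. The standard bounds for this problem are $O(1/\epsilon^2)$ and $O(mn\log(1/\epsilon))$ oracle calls. The faster rate $\sqrt m/\epsilon$ has been available only with an exact proximal oracle for every component. We introduce the random Gibbs bundle method (RGBM), which uses
$$\tilde O\big(n+\sqrt m/\epsilon\big)$$
subgradient calls. Thus all proximal steps of all components can be paid for at once, at the price of minimizing a single function by cutting planes. The bound is optimal up to logarithmic factors when $m\le n\le\epsilon^{-2}$ and $\epsilon\ge\sqrt m/n$. For $m=n^\beta$ with $1/2<\beta\le1$, we prove that $\sqrt m/n$ is the threshold below which no randomized algorithm has complexity nearly linear in $n$. For methods that stay in the span of the observed subgradients, we determine the complexity for all $m\le n$ and all accuracies, up to logarithmic factors. We also treat strongly convex sums with both smooth and nonsmooth parts.

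## 1. Introduction

This paper concerns the finite-sum problem
$$
f^*:=\min_{x\in X}\Big\{f(x):=\frac1m\sum_{i=1}^m f_i(x)\Big\}.\tag{1.1}
$$
Here $X\subset\mathbb R^n$ is a compact convex set with nonempty interior and diameter $D$, and each $f_i:\mathbb R^n\to\mathbb R$ is convex. A *query* $(i,x)$ with $x\in X$ returns $f_i(x)$ and a subgradient $f_i'(x)$. Our basic assumption is
$$
\|f_i'(x)\|\le M\qquad\text{for all }x\in X,\ i=1,\dots,m.\tag{1.2}
$$
An *$\epsilon$-solution* is a random point $\bar x\in X$ with $\mathbb E f(\bar x)-f^*\le\epsilon$. In this introduction we take $M$ and $D$ to be constants.

Problem (1.1) arises when $m$ agents each hold one function and report to a server. Often $f_i$ is itself the optimal value of a local problem, as in Lagrangian or Benders decomposition. Such functions are typically nonsmooth. A subgradient comes from one local solve, while a proximal point requires solving a different and possibly much harder problem.

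For smooth components, the finite-sum structure is well understood. Variance reduction [9, 13] and its accelerated forms [2, 16] avoid paying for all $m$ components at each step. The random gradient extrapolation method (RGEM) of Lan and Zhou [17] handles $L$-smooth components and a $\mu$-strongly convex objective with $O((m+\sqrt{mL/\mu})\log(1/\epsilon))$ gradients, contacting one random agent at a time.

For nonsmooth components, the known gains of this kind use a stronger oracle. Woodworth and Srebro [23] showed that $O(m\log(1/\epsilon)+\sqrt m/\epsilon)$ *proximal* calls suffice, and proved a nearly matching lower bound in high dimension. With subgradients alone, the available approaches are as follows.

- Stochastic subgradient descent uses $O(\epsilon^{-2})$ queries. This is optimal when $n\ge\epsilon^{-2}$ [5, 18]. Communication sliding [15] reduces the number of rounds but keeps the $\epsilon^{-2}$ dependence in the queries. Universal variance-reduced methods [21] also give this dependence in the Lipschitz case.
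- Cutting-plane methods use $O(mn\log(1/\epsilon))$ queries [18]. Dong et al. [10] improved this when each component depends on few variables, but their bound is still of order $mn$ for general components.

It is therefore natural to ask what the finite-sum structure is worth when $n<\epsilon^{-2}$ and only subgradients are available. Computing each proximal point by cutting planes would multiply the two costs and give $\tilde O(n\sqrt m/\epsilon)$ queries.

Our main result is that the two costs add. RGBM finds an $\epsilon$-solution with $\tilde O(n+\sqrt m/\epsilon)$ queries, which it makes during $O(\sqrt m/\epsilon)$ visits to uniformly random agents. It never needs a full subgradient of $f$. For example, when $m=\sqrt n$ and $\epsilon=n^{-3/4}$, both classical approaches use about $n^{3/2}$ queries and RGBM uses $\tilde O(n)$. A single function already requires $\Omega(n)$ queries at this accuracy. To our knowledge, no earlier subgradient method attains this bound.

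We complement the method with two lower bounds. The first shows that RGBM and the two classical methods together are optimal among linear-span methods for all $m\le n$. The second applies to every randomized algorithm and locates the accuracy at which nearly linear complexity ends.

The main new ingredient is a bundle procedure that operates on a log-concave probability measure. All agents share this measure. A visit may need many queries, but apart from a logarithmic number, each of them lowers one global potential by a constant. This potential has total range $\tilde O(n+k)$ over $k$ visits.

Several other ingredients are borrowed.

- The outer iteration is a randomized primal-dual splitting in the spirit of Point-SAGA [8] and RGEM. Its analysis uses the hypothetical updates of unsampled components, as in [1].
- Serious and null steps come from bundle methods [14].
- The volume argument is the one used for exponential weights over a convex body [3, 12].
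- Our lower bounds combine parallel chains [23], links hidden in random components [7, 22], and the wall function of Bubeck et al. [6].

Section 2 states the algorithm and the results. Section 3 develops the bundle procedure, and Section 4 analyzes RGBM. Section 5 proves the lower bounds. Section 6 discusses what remains open.

### 1.1. Notation and terminology

The norm $\|\cdot\|$ is Euclidean, $x^*$ is a minimizer of (1.1), and $t_+=\max\{t,0\}$. The symbols $\tilde O$ and $\tilde\Theta$ hide logarithmic factors. We write $c,c_0,C$ for positive absolute constants and $\mathrm{KL}$ for relative entropy. A probability measure on $X$ is *$\lambda$-strongly log-concave* if its density is proportional to $e^{-V}$ with $V-\frac\lambda2\|\cdot\|^2$ convex.

A *visit* is a maximal run of consecutive queries to the same component. We count queries and visits only. Other computation, including integration against known densities, is free, as it is for the center-of-gravity method.

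## 2. Algorithms and main results

### 2.1. RGBM for Lipschitz finite sums

RGBM maintains a convex potential $V_t$ on $X$ and a vector $h_i$ for each agent. The vector $h_i$ plays the role of a stored subgradient.

The method calls a deterministic procedure $\mathrm{GB}(\pi,q)$, defined in Section 3. Given a measure $\pi$ and an oracle for a convex function $q$, this procedure returns a point of $X$ and a piecewise linear convex function $\hat q\le q$.

> **Algorithm 1 (RGBM).**
>
> *Input:* $x^0\in X$, vectors $h_1^0,\dots,h_m^0$, parameters $a,\lambda>0$, and an iteration limit $k$.
>
> Set $V_0(z)=\frac\lambda2\|z-x^0\|^2$ and $\rho=\lambda/(8a)$. For $t=1,\dots,k$:
>
> 1. Let $\bar h^{t-1}=\frac1m\sum_ih_i^{t-1}$. Let $\pi_t$ be the probability measure on $X$ with density proportional to $\exp(-V_{t-1}(z)-a\langle\bar h^{t-1},z\rangle)$, and let $x^t$ be its mean.
> 2. Draw $i_t$ uniformly from $\{1,\dots,m\}$. Put
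> $$q_t(z)=a\big[f_{i_t}(z)-\langle h_{i_t}^{t-1},z-x^t\rangle\big],\qquad (z^t,\hat q_t)=\mathrm{GB}(\pi_t,q_t).$$
> 3. Set $V_t(z)=V_{t-1}(z)+a\langle\bar h^{t-1},z-x^t\rangle+\hat q_t(z)$.
> 4. Set $h_{i_t}^t=h_{i_t}^{t-1}-\rho(z^t-x^t)$, and $h_i^t=h_i^{t-1}$ for $i\ne i_t$.
>
> *Output:* $\bar x=\frac1k\sum_{t=1}^kx^t$.

Each $\pi_t$ is $\lambda$-strongly log-concave, and every query point lies in $X$.

**Theorem 2.1.** *Assume (1.2). Run RGBM with $h_i^0=0$ and*
$$
k=\Big\lceil\frac{8\sqrt m\,MD}{\epsilon}\Big\rceil,\qquad \Lambda=C\log(n+k),\qquad a=\frac{2(n+k)\Lambda}{k\epsilon},\qquad\lambda=\frac{4a\sqrt m\,M}{D},
$$
*where $C$ is a sufficiently large absolute constant. Then $\bar x$ is an $\epsilon$-solution. The method makes at most $k$ visits, and its expected number of queries is at most*
$$
480\,(n+k)\Lambda=\tilde O\Big(n+\frac{\sqrt m\,MD}{\epsilon}\Big).
$$

### 2.2. RGBM for strongly convex finite sums

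Now let $f_i=\phi_i+\chi_i$. Here $\phi_i$ is convex with an $L$-Lipschitz gradient on $\mathbb R^n$, and $\chi_i$ is convex and $M$-Lipschitz on $\mathbb R^n$. The oracle reveals only their sum. In place of (1.2), assume $\|f_i'\|\le G$ on $X$. The constant $G$ will appear only inside logarithms. Assume also that, for some $\mu>0$,
$$
f(x)-f^*\ge\tfrac\mu2\|x-x^*\|^2\qquad\text{for all }x\in X.\tag{2.1}
$$

**Theorem 2.2.** *Let $0<\epsilon<GD$, and put*
$$
S=\Big\lceil\log_2\frac{GD}{\epsilon}\Big\rceil,\qquad \Lambda=C\log\Big(n+m+\frac L\mu+\frac{M^2+G^2}{\mu\epsilon}\Big).
$$
*A sequence of $S$ runs of RGBM finds an $\epsilon$-solution with*
$$
K=O\Big(\Big(m+\sqrt{\frac{mL}{\mu}}\Big)S+\frac{\sqrt m\,M}{\sqrt{\mu\epsilon}}\Big)
$$
*visits and $O((nS+K)\Lambda)$ expected queries.*

For $M=0$, the number of visits has the form of the RGEM bound. RGEM remains preferable in that case, since it needs no additive $n$. For $M>0$, the usual subgradient term $M^2/(\mu\epsilon)$ is replaced by $n+\sqrt m\,M/\sqrt{\mu\epsilon}$, up to logarithms.

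### 2.3. Optimality of RGBM

In this subsection, $X$ is the unit ball and (1.2) holds with $M=1$. Let $Q(m,n,\epsilon)$ be the least worst-case expected number of queries with which a randomized algorithm finds an $\epsilon$-solution.

A *span method* is an algorithm whose query points and output lie in the linear span of the subgradients returned so far. It may choose components and coefficients adaptively and at random. Let $Q_{\rm span}$ be the complexity over this class. Restrictions of this type appear in the lower bound of Lan and Zhou [16].

With $x^0=0$ and $h_i^0=0$, RGBM is a span method. Indeed, by induction, each measure it constructs is invariant under reflection through the current span, so its mean lies in that span. The center-of-gravity method is a span method for the same reason, and so is stochastic subgradient descent.

Taking all components equal, the known lower bound for one function [5, 18] gives
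$$
Q(m,n,\epsilon)\ge c\min\{n,\epsilon^{-2}\}\qquad\text{for }\epsilon\le c_0.\tag{2.2}
$$

**Theorem 2.3.** *Let $2\le m\le n$ and $\epsilon\le c_0$.*

*(a) If $n\ge64$ and $\epsilon\le c/\sqrt{m\log m}$, then every span method that finds $\epsilon$-solutions makes, on some instance, at least*
$$c\min\Big\{mn,\ \frac{\sqrt m}{\epsilon\sqrt{\log m}}\Big\}$$
*visits in expectation, however many queries it makes per visit.*

*(b) If $\epsilon\le\sqrt m/n$, then*
$$Q(m,n,\epsilon)\ge\frac{c}{\log n}\min\big\{m\sqrt n,\ (mn)^{1/3}\epsilon^{-2/3}\big\}.$$

**Corollary 2.4.** *Let $2\le m\le n$ and $\epsilon\le c_0$.*

*(a) If $\epsilon\ge\sqrt m/n$, then $Q=\tilde\Theta(\min\{n,\epsilon^{-2}\})$, as for a single function.*

*(b) Fix $1/2<\beta\le1$ and $\omega>0$, and let $m=\lfloor n^\beta\rfloor$ and $\epsilon=n^{-\omega}$. Then $Q\le n^{1+o(1)}$ if and only if $\omega\le1-\beta/2$.*

*(c) At every accuracy,*
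$$Q_{\rm span}=\tilde\Theta\Big(\min\Big\{\frac1{\epsilon^2},\ n+\frac{\sqrt m}{\epsilon},\ mn\Big\}\Big).$$

*Proof.* The upper bounds follow from Theorem 2.1 and the two classical methods. The lower bound in (a) is (2.2). In (b), when $\omega>1-\beta/2$, both exponents $\beta+1/2$ and $(1+\beta+2\omega)/3$ in Theorem 2.3(b) exceed one.

For (c), use (2.2) alone if $\epsilon\ge n^{-1/2}$. Otherwise combine it with Theorem 2.3(a). When the hypotheses of that part fail, either $mn=O(1)$ or $\sqrt m/\epsilon=O(n\sqrt{\log m})$, and (2.2) again suffices. ∎

### 2.4. RGBM for distributed optimization

There are two ways to run RGBM on a star network. The server can execute GB itself. Each query is then one exchange of $O(n)$ numbers with one agent, so Theorem 2.1 also bounds the number of exchanges.

Alternatively, the server can send a description of $\pi_t$ to the selected agent, who executes GB locally. This takes only $k=O(\sqrt m\,MD/\epsilon)$ rounds, but the messages are longer because they contain cuts. In either version, agents are selected uniformly, and no step waits for all of them.

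## 3. The Gibbs bundle procedure

### 3.1. Log-concave measures

We need two standard facts. The second is a form of Grünbaum's inequality [11].

**Lemma 3.1.** *(a) Let $\pi$ be $\lambda$-strongly log-concave on $X$ with mean $\bar z$. For every vector $\theta$ and every probability measure $\nu$ on $X$,*
$$
\log\mathbb E_\pi e^{\langle\theta,z-\bar z\rangle}\le\frac{\|\theta\|^2}{2\lambda},\qquad \mathrm{KL}(\nu\|\pi)\ge\frac\lambda2\|\mathbb E_\nu z-\bar z\|^2.
$$
*(b) If $\nu$ is log-concave on $X$ and $\varphi$ is continuous and concave, then $\nu\{\varphi\ge\mathbb E_\nu\varphi\}\ge1/e$.*

*Proof.* (a) Every exponential tilt of $\pi$ is $\lambda$-strongly log-concave. By the Brascamp–Lieb inequality [4], its covariance is at most $I/\lambda$. These covariances are the Hessians of the logarithmic moment generating function, which proves the first bound. For the second, optimize over $\theta$ in
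$$\mathrm{KL}(\nu\|\pi)\ge\mathbb E_\nu\langle\theta,z-\bar z\rangle-\log\mathbb E_\pi e^{\langle\theta,z-\bar z\rangle}.$$

(b) The function $F(t)=\nu\{\varphi\ge t\}$ is log-concave by Prékopa's theorem [20]. Also, $\nu\{F(\varphi)\le u\}\le u$ for $u\in(0,1)$. Jensen's inequality gives
$$\log F(\mathbb E_\nu\varphi)\ge\mathbb E_\nu\log F(\varphi)\ge\int_0^1\log u\,du=-1.\qquad∎$$

### 3.2. The procedure

Let $\pi$ be $\lambda$-strongly log-concave with mean $\bar z$, and let $q$ be convex. A query at $z$ produces the cut
$$\ell_z(y)=q(z)+\langle q'(z),y-z\rangle\le q(y).$$
For the current model $\hat q$, let $\pi^s$ be the probability measure proportional to $e^{-s\hat q}\pi$. The procedure raises $s$ to one and refines $\hat q$ whenever it proves too low.

> **Algorithm 2: $\mathrm{GB}(\pi,q)$.**
>
> Query $\bar z$. Set $\hat q=\ell_{\bar z}$ and $s=s_0:=\min\{1,\sqrt\lambda/\|q'(\bar z)\|\}$, with $s_0=1$ if $q'(\bar z)=0$.
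>
> While $s<1$:
>
> 1. Let $s'$ be the largest number in $[s,\min\{2s,1\}]$ with $\mathrm{KL}(\pi^{s'}\|\pi^s)\le1$.
> 2. Query the mean $z$ of $\pi^{s'}$.
> 3. If $q(z)\le\mathbb E_{\pi^{s'}}\hat q+1/s$, set $s\leftarrow s'$ (*serious step*). Otherwise set $\hat q\leftarrow\max\{\hat q,\ell_z\}$ (*null step*).
>
> Return $\hat q$ and a queried point $z^+$ minimizing $r(z):=q(z)+\frac\lambda8\|z-\bar z\|^2$.

### 3.3. Convergence of the procedure

The key feature of the next bound is the term $N/240$. A call that uses many queries returns a proportionally stronger inequality.

**Theorem 3.2.** *GB stops after a finite number $N$ of queries. Its output satisfies $\hat q\le q$ and*
$$
-\log\mathbb E_\pi e^{-\hat q}\ \ge\ q(z^+)+\frac\lambda8\|z^+-\bar z\|^2+\frac N{240}-1-2b,\qquad b:=\log_2\frac1{s_0}.\tag{3.1}
$$

*Proof.* Clearly $\hat q\le q$ throughout. Consider any finite initial part of the execution, containing $N$ queries. Let $r^*$ be the minimum of $r$ over these queries. With $r^*$ held fixed, follow the quantity
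$$
\Phi=-\log\mathbb E_\pi\exp\{-s(\hat q-r^*)\}
$$
as $s$ and $\hat q$ change. Let $\Phi_{\rm end}$ be its last value, and let $\Phi_{\max}$ be the maximum of zero and all its values. Since $r^*\le q(\bar z)$, Lemma 3.1(a) shows that initially
$$\Phi\ge-\frac{s_0^2\|q'(\bar z)\|^2}{2\lambda}\ge-\frac12.$$

*Null steps.* The function $\varphi=\ell_z-\hat q$ is concave. Since $z$ is the mean of $\pi^{s'}$,
$$\mathbb E_{\pi^{s'}}\varphi=q(z)-\mathbb E_{\pi^{s'}}\hat q>1/s.$$
By Lemma 3.1(b), the set $A=\{\varphi\ge1/s\}$ has $\pi^{s'}(A)\ge1/e$. Data processing gives
$$
1\ge\mathrm{KL}(\pi^{s'}\|\pi^s)\ge\pi^{s'}(A)\log\frac1{\pi^s(A)}-\log2.
$$
Thus $\pi^s(A)\ge\exp\{-e(1+\log2)\}>1/100$. The step therefore increases $\Phi$ by
$$
-\log\mathbb E_{\pi^s}e^{-s\varphi_+}\ge\frac{1-1/e}{100}>\frac1{160}.\tag{3.2}
$$

*Serious steps.* Let $\Phi$ and $\Phi'$ be the values before and after the step, and put $u=\mathbb E_{\pi^{s'}}\hat q-r^*$. The density of $\pi^s$ with respect to $\pi$ is $\exp\{\Phi-s(\hat q-r^*)\}$. Hence
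$$
\Phi'-\Phi=(s'-s)u+\mathrm{KL}(\pi^{s'}\|\pi^s),\qquad \mathrm{KL}(\pi^{s'}\|\pi)=\Phi'-s'u.
$$
The acceptance test, the inequality $r(z)\ge r^*$, and Lemma 3.1(a) imply
$$
u\ge q(z)-r^*-\frac1s\ge-\frac\lambda8\|z-\bar z\|^2-\frac1s\ge-\frac14(\Phi'-s'u)-\frac1s.
$$
Since $s'\le1$, it follows that $u\ge-\Phi_{\max}/3-4/(3s)$. Therefore
$$
\Phi'-\Phi\ge\mathrm{KL}(\pi^{s'}\|\pi^s)-\frac{s'-s}{3}\Phi_{\max}-\frac43\cdot\frac{s'-s}{s}.\tag{3.3}
$$

*Summation.* Over the serious steps, $\sum(s'-s)\le1$. Also $\sum(s'-s)/s\le b$, because $y-1\le\log_2y$ for $y\in[1,2]$.

At most $b+1$ serious steps have $s'=\min\{2s,1\}$. By continuity, all other serious steps have $\mathrm{KL}(\pi^{s'}\|\pi^s)=1$. Define
$$P=\frac{(N-2-b)_+}{160},\qquad Y=\Phi_{\rm end}+\frac43b+\frac12.$$
Summing (3.2) and (3.3) from the beginning gives
$$
Y\ge P-\Phi_{\max}/3.\tag{3.4}
$$
If $\Phi_{\max}>0$, summing from the moment when it is attained gives $Y\ge\frac23\Phi_{\max}$. If $\Phi_{\max}=0$, the same inequality follows from (3.4). Substituting it into (3.4) yields $Y\ge\frac23P$, and hence
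$$
\Phi_{\rm end}\ge\frac N{240}-1-2b.
$$

On the other hand, Jensen's inequality and $\hat q\le q$ give $\Phi_{\rm end}\le\max_Xq-\min_Xq$. So $N$ is bounded and the procedure stops. At termination $s=1$ and $r^*=r(z^+)$, which proves (3.1). ∎

## 4. Convergence analysis of RGBM

We first prove one inequality that controls both the error and the total number of queries.

**Proposition 4.1.** *Suppose $\|f_i'\|\le G$ on $X$ and $\|h_i^0\|\le G$ for all $i$. Let $N$ be the total number of queries made by RGBM, and set*
$$
\sigma^2=\mathbb E\,\frac1m\sum_{i=1}^m\|f_i'(\bar x)-h_i^0\|^2,
$$
$$
\mathcal E=1+n\log(1+akGD)+k\Big[1+2\log_2\Big(1+\frac{2aG}{\sqrt\lambda}+k\sqrt\lambda\,D\Big)\Big].
$$
*Then*
$$
ak\,\mathbb E[f(\bar x)-f^*]+\frac{\mathbb EN}{240}\ \le\ \frac\lambda2\|x^0-x^*\|^2+\frac{8ma^2\sigma^2}{\lambda}+\mathcal E.\tag{4.1}
$$

*Proof.* Put $Z_t=\int_Xe^{-V_t(z)}dz$. We bound $\mathbb E\log(Z_0/Z_k)$ from below and from above.

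*One iteration.* Let $Z_t'=\int_X\exp\{-V_{t-1}(z)-a\langle\bar h^{t-1},z-x^t\rangle\}dz$. Since $x^t$ is the mean of $\pi_t$,
$$
\frac{Z_{t-1}}{Z_t'}=\mathbb E_{\pi_t}e^{a\langle\bar h^{t-1},z-x^t\rangle}\ge1,\qquad\frac{Z_t}{Z_t'}=\mathbb E_{\pi_t}e^{-\hat q_t}.
$$
We have $\|h_i^t\|\le G+k\rho D$, and so $\|q_t'(x^t)\|\le2aG+k\lambda D/8$. Thus $1+2b$ in Theorem 3.2 is at most the square bracket in $\mathcal E$, which we denote by $E_0$. Let $d^t=z^t-x^t$, and let $N_t$ be the number of queries in iteration $t$. Theorem 3.2 gives
$$
\log\frac{Z_{t-1}}{Z_t}\ge a\big[f_{i_t}(z^t)-\langle h_{i_t}^{t-1},d^t\rangle\big]+\frac\lambda8\|d^t\|^2+\frac{N_t}{240}-E_0.\tag{4.2}
$$

Define $u_i^t=\sum_{\tau\le t}\mathbf 1\{i_\tau=i\}d^\tau$, so that $h_i^t=h_i^0-\rho u_i^t$. For $i=i_t$,
$$
-a\langle h_i^{t-1},d^t\rangle=-a\langle h_i^0,d^t\rangle+\frac\lambda{16}\big(\|u_i^t\|^2-\|u_i^{t-1}\|^2-\|d^t\|^2\big).
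$$
Summing (4.2), we obtain
$$
\log\frac{Z_0}{Z_k}\ge a\sum_t\big[f_{i_t}(z^t)-\langle h_{i_t}^0,d^t\rangle\big]+\frac\lambda{16}\Big(\sum_i\|u_i^k\|^2+\sum_t\|d^t\|^2\Big)+\frac N{240}-kE_0.\tag{4.3}
$$

*Passing to the output.* Let $z_i^t$ be the point that GB would return in iteration $t$ if $i_t=i$. It is determined by $i_1,\dots,i_{t-1}$. Put
$$d_i^t=z_i^t-x^t,\qquad w_i=\sum_td_i^t=\sum_t(z_i^t-\bar x).$$
Uniform sampling and the subgradient inequality at $\bar x$ give
$$
\begin{aligned}
\mathbb E\sum_t\big[f_{i_t}(z^t)-\langle h_{i_t}^0,d^t\rangle\big]
&=\mathbb E\,\frac1m\sum_i\sum_t\big[f_i(z_i^t)-\langle h_i^0,d_i^t\rangle\big]\\
&\ge k\,\mathbb Ef(\bar x)+\mathbb E\,\frac1m\sum_i\langle f_i'(\bar x)-h_i^0,w_i\rangle.
\end{aligned}\tag{4.4}
$$
The difference
$$mu_i^k-w_i=\sum_t(m\mathbf 1\{i_t=i\}-1)d_i^t$$
is a sum of martingale differences. Its second moment is $(m-1)\sum_t\mathbb E\|d_i^t\|^2$. Since $\frac1m\sum_i\mathbb E\|d_i^t\|^2=\mathbb E\|d^t\|^2$, we get
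$$
\frac1m\sum_i\mathbb E\|w_i\|^2\le2m\,\mathbb E\Big(\sum_i\|u_i^k\|^2+\sum_t\|d^t\|^2\Big).\tag{4.5}
$$
Insert (4.4) and (4.5) into (4.3), and use
$$a\langle g,w\rangle+\frac{\lambda}{32m}\|w\|^2\ge-\frac{8ma^2}{\lambda}\|g\|^2.$$
The result is
$$
\mathbb E\log\frac{Z_0}{Z_k}\ge ak\,\mathbb Ef(\bar x)-\frac{8ma^2\sigma^2}\lambda+\frac{\mathbb EN}{240}-kE_0.\tag{4.6}
$$

*The range of the potential.* Let $U=V_k-V_0$. For each fixed $x\in X$, the inequality $\hat q_t\le q_t$ gives
$$
V_t(x)-V_{t-1}(x)\le af_{i_t}(x)+a\langle\bar h^{t-1}-h_{i_t}^{t-1},x-x^t\rangle.
$$
The last term has conditional mean zero. Hence $\mathbb EU(x)\le akf(x)$.

For $\eta\in(0,1)$, restrict the integral defining $Z_k$ to $(1-\eta)x^*+\eta X$. Convexity of $V_k$ and $V_0\ge0$ imply
$$
Z_k\ge\eta^ne^{-(1-\eta)V_k(x^*)}\int_Xe^{-V_0(\xi)-\eta U(\xi)}d\xi.
$$
Apply Jensen's inequality with the measure $e^{-V_0}/Z_0$ and take expectations. Since $f\le f^*+GD$ on $X$,
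$$
\mathbb E\log\frac{Z_0}{Z_k}\le n\log\frac1\eta+\frac\lambda2\|x^0-x^*\|^2+akf^*+\eta\,akGD.
$$
Choose $\eta=1/(1+akGD)$ and compare with (4.6). This proves (4.1). ∎

### 4.1. Convergence analysis for Lipschitz finite sums

**Proof of Theorem 2.1.** Apply Proposition 4.1 with $G=M$ and $\sigma\le M$. The first two terms on the right of (4.1) sum to at most
$$4a\sqrt m\,MD\le ak\epsilon/2.$$

The parameter choices give $aMD\le(n+k)\Lambda/(4\sqrt m)$. Moreover,
$$\frac{(aM)^2}{\lambda}=\frac{aMD}{4\sqrt m},\qquad\lambda D^2=4\sqrt m\,aMD.$$
Both logarithms in $\mathcal E$ therefore have arguments at most $4k(n+k)\Lambda$. For $C$ sufficiently large,
$$\mathcal E\le(n+k)\Lambda=ak\epsilon/2.$$
Consequently,
$$
ak\,\mathbb E[f(\bar x)-f^*]+\frac{\mathbb EN}{240}\le ak\epsilon=2(n+k)\Lambda.
$$
Both terms on the left are nonnegative, so both claims follow. ∎

### 4.2. Convergence analysis for strongly convex finite sums

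**Proof of Theorem 2.2.** Let $\phi$ and $\chi$ be the averages of the $\phi_i$ and the $\chi_i$. By optimality, some $g^*\in\partial\chi(x^*)$ satisfies $\langle\nabla\phi(x^*)+g^*,x-x^*\rangle\ge0$ on $X$. Together with [19, Theorem 2.1.5], this gives
$$
\frac1m\sum_i\|\nabla\phi_i(x)-\nabla\phi_i(x^*)\|^2\le2L\big[\phi(x)-\phi(x^*)-\langle\nabla\phi(x^*),x-x^*\rangle\big]\le2L[f(x)-f^*].
$$
Hence, for $x,y\in X$,
$$
\frac1m\sum_i\|f_i'(x)-f_i'(y)\|^2\le8M^2+8L\big[f(x)+f(y)-2f^*\big].\tag{4.7}
$$

Put $\epsilon_s=2^{1-s}GD$ for $s=1,\dots,S$, so that $\epsilon_s\ge\epsilon$. Run $s$ starts at the previous output $x^0$; the first run starts anywhere in $X$. Assume inductively that $\mathbb Ef(x^0)-f^*\le\epsilon_s$. Use $m$ queries to set $h_i^0=f_i'(x^0)$, and choose
$$
\kappa=1+\frac{L+M^2/\epsilon_s}{\mu},\qquad k=\lceil96\sqrt{m\kappa}\rceil,\qquad a=\frac{4(n+k)\Lambda}{k\epsilon_s},\qquad\lambda=8a\mu\sqrt{m\kappa}.
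$$

Condition (2.1) implies $D\le4G/\mu$. Therefore $akGD$, $aG/\sqrt\lambda$ and $k\sqrt\lambda D$ are bounded by fixed polynomials in $\Lambda$ and the argument of the logarithm defining $\Lambda$. For large $C$, it follows that $\mathcal E\le(n+k)\Lambda=ak\epsilon_s/4$.

Write $\Delta=\mathbb Ef(\bar x)-f^*$. Apply Proposition 4.1 conditionally on $x^0$, and then use (2.1) and (4.7). This yields
$$
ak\Delta+\frac{\mathbb EN}{240}\le16a\sqrt{m\kappa}\,\epsilon_s+8a\sqrt{m\kappa}\,\Delta+\frac{ak\epsilon_s}4\le\frac{ak}{12}(5\epsilon_s+\Delta).
$$
Thus $\Delta\le\epsilon_s/2$ and $\mathbb EN\le400(n+k)\Lambda$. Summing $m+k$ over the $S$ runs gives the stated $K$, and summing the query bounds completes the proof. ∎

## 5. Lower complexity bounds

### 5.1. The hard instances

Fix integers $p\ge1$ and $J\ge32$ with $pJ\le n$. Let $v_{r,j}$, for $r\le p$ and $j\le J$, be orthonormal vectors. Put $\alpha=(pJ)^{-1/2}$ and $\gamma=\alpha/(2J)$. Chain $r$ consists of the $J$ affine *links*
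$$
\ell_{r,1}(x)=\alpha-\langle v_{r,1},x\rangle,\qquad\ell_{r,j}(x)=\langle v_{r,j-1}-v_{r,j},x\rangle-\gamma\quad(j\ge2).
$$
They satisfy
$$
\sum_{j=1}^J\ell_{r,j}(x)\ge\frac\alpha2-\langle v_{r,J},x\rangle.\tag{5.1}
$$
Assign each link an independent uniform owner $o_{r,j}\in\{1,\dots,m\}$. Let $I_i$ be the set of links owned by $i$.

**Instance A.** The $v_{r,j}$ are coordinate vectors, and
$$f_i(x)=\frac12\Big(\sum_{e\in I_i}\ell_e(x)_+^2\Big)^{1/2}.$$
The oracle returns the gradient where $f_i>0$, and zero elsewhere.

**Instance B.** Put $\delta^2=4\log(64mn^2)/n$, and suppose $4\delta^2pJ^2\le1$. The $v_{r,j}$ form a uniformly random orthonormal family. Following [6], define a wall
$$
W(x)=2\delta\max\big\{\langle w,x\rangle:\ \|w\|\le1,\ |\langle w,v_{r,j}\rangle|\le\delta\ \text{for all }r,j\big\}-\gamma,
$$
and set
$$f_i(x)=\tfrac12\max\Big\{0,\ W(x),\ \max_{e\in I_i}\ell_e(x)\Big\}.$$
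The oracle breaks ties in the displayed order, with a fixed order on the links. For $W$, it uses the maximizer $w$ of least norm.

In both instances the components are convex, nonnegative and $1$-Lipschitz. For A, this uses that the matrix of link normals has norm at most two. All links are nonpositive at the unit vector $x^*=\alpha\sum_{r,j}v_{r,j}$. In B, also $W(x^*)\le2\delta^2pJ\alpha-\gamma\le0$. Hence $f^*=0$ in both cases.

**Proposition 5.1.** *Let $m\ge2$ and $H=6pJ/m+\log_2(16m)$. Each of the following holds with probability at least $3/4$.*

*(a) On Instance A, a deterministic span method making at most $mJ/12$ visits has error at least $\sqrt p/(8m\sqrt{JH})$.*

*(b) On Instance B, a deterministic algorithm making at most $mJ/12$ queries has error at least $\sqrt p/(16mH\sqrt J)$.*

*Proof.* *A reduced oracle.* Initially no link is discovered. When component $i$ is queried, discover the first undiscovered link of any chain if its owner is $i$, and repeat as long as possible. Discovering link $(r,j)$ also discovers $v_{r,j}$. After this operation, every undiscovered link in $I_i$ has $j\ge2$ and involves two undiscovered vectors.

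The *reduced oracle* then answers using only the discovered links. In the definition of $W$, it keeps only the constraints for discovered vectors. We run the algorithm against this oracle, stopping it at its budget.

*The reduced oracle usually agrees with the true one.* In A, induction shows that all queries lie in the span of the discovered vectors. Every undiscovered link of the queried component therefore equals $-\gamma$, and the answers agree.

In B, let $x_\perp$ be the component of a query or output $x$ orthogonal to the discovered vectors. Condition on the owners and the vectors discovered so far. Each remaining vector is then uniform on the unit sphere of a subspace of dimension at least $n/2$. Concentration on the sphere and a union bound show that
$$
|\langle v,x\rangle|\le\delta\|x_\perp\|\qquad\text{for all such }x\text{ and all undiscovered }v,\tag{5.2}
$$
except with probability at most $4mn^2e^{-n\delta^2/4}=1/16$.

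The least-norm maximizer for the reduced wall lies in the span of $x_\perp$ and the discovered vectors. Under (5.2), it satisfies the omitted constraints, so it is also the least-norm maximizer for the true wall. Moreover, $x_\perp/\|x_\perp\|$ is feasible for the true wall when $x_\perp\ne0$. Thus, in all cases,
$$
W(x)\ge2\delta\|x_\perp\|-\gamma.\tag{5.3}
$$
By (5.2), the right side is at least the value of every undiscovered link of the queried component. The two oracles therefore give the same answers.

*Most chains remain unfinished.* Fix a chain $r$. Let $\tau_j$ count the visits that begin after link $j-1$ is discovered, up to and including the visit that discovers link $j$. For $j=1$, count from the start. Set $\tau_j=\infty$ if link $j$ is never discovered.

Condition on all vectors and on all owners except $o_{r,j},\dots,o_{r,J}$. This determines $\tau_1,\dots,\tau_{j-1}$. It also determines the sequence of components visited for as long as link $j$ remains undiscovered. Since $o_{r,j}$ is uniform, the conditional probability that $\tau_j<\lfloor m/2\rfloor$ is at most $1/2$.

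The number of indices with $\tau_j\ge\lfloor m/2\rfloor\ge m/3$ therefore stochastically dominates a $\mathrm{Binomial}(J,1/2)$ variable. If the chain is finished within $mJ/12$ visits, there are at most $J/4$ such indices. This has probability at most $e^{-J/8}\le e^{-4}$. By Markov's inequality, at least $p/2$ chains remain unfinished, except with probability $2e^{-4}<1/16$.

Finally, a Chernoff bound gives $\max_i|I_i|\le H$, except with probability $m2^{-H}\le1/16$.

*The error.* Assume that none of these exceptional events occurs, and let $x$ be the output. In A, (5.1) is at least $\alpha/2$ for each unfinished chain. Hence
$$f(x)\ge\frac1{2m\sqrt H}\sum_e\ell_e(x)_+\ge\frac{p\alpha}{8m\sqrt H}.$$

In B, suppose first that $\delta\|x_\perp\|\le\alpha/4$. Then (5.1) is at least $\alpha/4$ for each unfinished chain, and $f(x)\ge p\alpha/(16mH)$. Otherwise (5.3) gives $f(x)\ge\alpha/8\ge p\alpha/(16mH)$. Substituting $\alpha=(pJ)^{-1/2}$ proves both claims. ∎

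### 5.2. Proof of Theorem 2.3

Suppose a randomized algorithm has expected error at most $\epsilon$ and expected cost at most $T$. With probability at least $1/2$, its error is at most $4\epsilon$ and its cost is at most $4T$. Fix its random seed and apply Proposition 5.1. This shows that $T>mJ/48$ whenever the relevant error bound in that proposition exceeds $4\epsilon$.

For (a), choose, with a sufficiently small constant $c_1$,
$$
J=\Big\lfloor\min\Big\{\frac n2,\ \frac{c_1}{\epsilon\sqrt{m\log m}}\Big\}\Big\rfloor,\qquad p=\Big\lceil\frac m{2J}\Big\rceil.
$$
The hypotheses give $J\ge32$ and $pJ\le m/2+J\le n$. Also,
$$H=O((1+J/m)\log m),\qquad\frac{p}{1+J/m}\ge\frac m{4J}.$$
The error in Proposition 5.1(a) is thus at least $c/(J\sqrt{m\log m})$. This exceeds $4\epsilon$ for small $c_1$, which proves (a).

For (b), put $n'=1/(4\delta^2)=\Theta(n/\log n)$, and choose
$$
J_0=\min\Big\{\sqrt{n'},\ \Big(\frac{c_1\sqrt{n'}}{m\epsilon\log m}\Big)^{2/3}\Big\},\qquad J=\lfloor J_0\rfloor.
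$$
It suffices to prove $Q=\Omega(mJ_0)$. If $J<\max\{32,n'/m\}$, then $mJ_0=O(n)$. The claim then follows from (2.2), because $\epsilon^{-2}\ge n^2/m\ge n$.

Otherwise take $p=\lfloor n'/J^2\rfloor\ge n'/(2J^2)$. Then $4\delta^2pJ^2\le1$ and $pJ\le m$, so $H=O(\log m)$. The error in Proposition 5.1(b) is at least
$$\frac{c\sqrt{n'}}{mJ^{3/2}\log m},$$
which exceeds $4\epsilon$ for small $c_1$. This proves (b). ∎

## 6. Concluding remarks

We have shown that subgradients suffice to attain the proximal rate for nonsmooth finite sums, at an additive cost nearly linear in the dimension. For $m\le n$ and $\epsilon\ge\sqrt m/n$, splitting an objective among $m$ agents therefore costs only logarithmic factors in oracle complexity. For span methods with $m\le n$, the complexity is determined at every accuracy.

Two questions are not settled here. First, for unrestricted algorithms with $\epsilon\ll\sqrt m/n$, our upper and lower bounds do not match. Theorem 2.3(a) shows that a polynomial improvement in this range must leave the span of the observed subgradients. Second, RGBM uses exact integrals against log-concave measures, and we have not bounded its arithmetic cost. It would be useful to obtain the same amortized guarantee with an inexpensive barrier in place of the Gibbs measure.
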